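# Canonizing graphs with an excluded minor in logarithmic space

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $h$, graphs without a $K_h$ minor can be canonically labeled in deterministic logarithmic space. Hence graph isomorphism is in $\mathsf L$ on every proper minor-closed class. This answers a question of Elberfeld and Schweitzer.

## 1. Introduction

A *canonical labeling* numbers the vertices of each input graph so that isomorphic inputs become equal. Logspace isomorphism tests are known for trees [16], planar graphs [1], graphs excluding $K_5$ or $K_{3,3}$ [2], graphs of bounded genus [6] and graphs of bounded treewidth [7]. Elberfeld and Schweitzer [7] asked whether these results extend to every class with an excluded minor.

For such classes, Ponomarenko [18] gave a polynomial-time test and Grohe [9] bounded the Weisfeiler–Leman dimension. Grohe, Neuen and Wiebking [11] obtained time $n^{\operatorname{polylog}h}$. Lokshtanov, Pilipczuk, Pilipczuk and Saurabh [17] obtained time $f(h)n^{O(1)}$. To my knowledge, even membership in $\mathsf{NC}$ was open.

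**Theorem 1.** For every $h$ there is a deterministic logspace algorithm that computes a canonical labeling of any given $K_h$-minor-free graph.

Tree isomorphism is $\mathsf L$-hard [15], so the complexity is determined exactly.

**Corollary 2.** On inputs from any proper minor-closed class, graph isomorphism is in $\mathsf L$, and isomorphisms can be found in logspace. The problem is $\mathsf L$-complete if the class contains all trees.

Membership of the input in the class is a promise. The proof uses finite obstruction sets, and we make no claim of uniformity in $h$.

**Outline.** We reduce to bounded treewidth. As in [17], each highly connected part of the graph consists of a rigid surface-like piece and a remainder of bounded treewidth. There are two main difficulties.

The first is to find the rigid piece, invariantly and in logspace. Sections 3–5 locate the vortices of an almost embedded graph using boundedly many applications of Menger's theorem. They then decide exactly whether two vertices lie in a connected set that does not cut across a grid. Sections 7 and 8 use this to define faces.

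The second is that the rigid piece has many orderings, which we cannot try at every level of a decomposition. Section 8 ties the number of orderings to the number of large subproblems. Section 9 unfolds all the choices into one graph of polynomial size and bounded treewidth. This trade-off follows the idea of [1, 7, 16].

## 2. Preliminaries

We write $N(X)$ and $N[X]$ for open and closed neighborhoods, and $G/X$ for $G$ with $X$ identified to one vertex. Genus means Euler genus. Homology has coefficients in $\mathbb Z_2$. A cycle is *peripheral* if it is induced and nonseparating. *Invariant* means commuting with isomorphisms.

The words *bounded* and *large* refer to constants independent of the input. "A large object yields a large object" means that for each required output size, some input size suffices.

The *torso* of $G$ on $B$ is $G[B]$ with a clique added on the neighborhood of each component of $G-B$. The *trace* of $X$ is $X\cap B$. Connected sets meeting $B$ have connected traces in the torso, and adjacent such sets have adjacent traces.

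### Known results

We use the following, with all parameters fixed.

- **(R)** [19] Undirected connectivity is in $\mathsf L$. Given three involutions acting transitively on a set, and a starting point, one can compute in logspace an invariant linear order of the set.
- **(EJT)** [5] Treewidth at most $t$ is decidable in logspace, as is every monadic second-order (MSO) property of such graphs.
- **(EK)** [6] Genus at most $g$ is decidable in logspace, and an embedding can be computed.
- **(ES)** [7] Graphs of treewidth at most $t$ can be canonically labeled in logspace.
- **(RS)** [22] For every $p$ there is $d$ with the following property. Let $G=\Gamma\cup K$, with $\Gamma$ drawn in a surface. Suppose $v$ is surrounded by $d$ disjoint cycles of $\Gamma$ bounding nested discs whose interiors contain no vertex of $K$. Then any $p$ disjoint paths with ends in $K$ can be replaced by disjoint paths joining the same pairs and avoiding $v$.
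- **(GNW)** For every $h$ there is $t$ with the following property. Let a $K_h$-minor-free graph consist of a connected set $Z$ and $h$ further vertices, each adjacent to $Z$. Every automorphism group fixing those $h$ vertices has an orbit of size at most $t$ in $Z$. This follows from the closure theorem of [11], since refinement color classes are unions of orbits.

**Lemma 2.1.** For fixed $p$, one can construct $p$ disjoint $U$–$U'$ paths in logspace whenever they exist.

*Proof.* It suffices to augment a system of $j<p$ paths in the usual split-vertex residual network. Residual arcs lead backwards along each path, so the reached part of each path is an initial segment. Store the ends of these $j$ segments. Repeatedly advance one end by the first available detour outside the paths, found by (R).

Any step of this deterministic process can be recomputed. So we can trace back an augmenting walk from the sink. Erase its loops by jumping to last occurrences. ∎

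### Grids and havens

An *$r$-grid* is a minor model of the $r\times r$ grid. Its rows, columns and concentric *rings* are the corresponding unions of branch sets. A *coarsening* of a grid is a grid in which every branch set contains an old branch set. A set $X$ *roots* a grid if it meets every branch set.

- **(G1)** [3] If $X$ meets $\ell^4$ branch sets at distance at least $\ell$ from the border, then $X$ roots a coarsening of order $\ell$.
- **(G2)** If $X$ roots no coarsening of order $b$ of an $rb$-grid, then some $r$-subgrid avoids $X$. To see this, divide the grid into blocks. By repetition, boundedly many such sets can be avoided together.

A *haven of order $k$* assigns to each vertex set $T$ with $|T|<k$ a component $\beta(T)$ of $G-T$, so that $\beta(T')\subseteq\beta(T)$ for $T\subseteq T'$. A set $L$ is *$k$-linked* if, for each such $T$, some component contains more than half of $L$. These components form a haven.

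For an $r$-grid and $|T|\le r/2$, the rows and columns missing $T$ lie in one component of $G-T$. This component contains all but at most $|T|^2$ branch sets. It equals $\beta(T)$ exactly when $\beta(T)$ meets more than $|T|^2$ branch sets.

The grid is *$t$-anchored* if this holds whenever $|T|\le t$, and *anchored* if it is $\lfloor r/2\rfloor$-anchored. Coarsenings of anchored grids are anchored. A set is *$r$-spread* if it roots an anchored $r$-grid. We say *spread* when $r$ is large.

By the grid theorem [23], large treewidth gives a large grid, and a haven of large order has a large anchored grid.

For a bounded set $A$, give $G-A$ the haven $T\mapsto\beta(A\cup T)$. Its anchored grids are anchored in $G$. Conversely, a large anchored grid of $G$ has a large subgrid anchored in $G-A$.

## 3. Cores

The following is a variant of Grohe's quasi-4-connected components [10].

**Lemma 3.1.** Given $G$ and a haven $\beta$ of large constant order, one can compute invariantly in logspace a torso $Q$, the *core*, with these properties.

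1. $Q$ is 3-connected and is a minor of $G$, each vertex lying in its own branch set.
2. Every component $U$ of $G-V(Q)$ has at most three neighbors, its *gates*. We have $U\ne\beta(N(U))$, and every gate has a neighbor in $\beta(N(U))$.
3. $\beta_Q(T)=\beta(T)\cap V(Q)$ is a haven of order three less, and $Q/\beta_Q(T)$ is planar whenever $|T|\le3$.

*Proof.* In Tutte's decomposition along separations of order at most two, $\beta$ selects a 3-connected torso $H$. It is a topological minor of $G$, with vertex set
$$\bigcap_{|T|\le2}\bigl(T\cup\beta(T)\bigr).$$
It inherits a haven $\beta_H$.

A *flap* of $H$ is a nonempty set $Y$ with $|N(Y)|\le3$ that avoids $\beta_H(N(Y))$. By 3-connectivity, $|N(Y)|=3$. Submodularity of $|N(\cdot)|$ shows that the union of two intersecting flaps is a flap. So maximal flaps are disjoint. Two of them are joined by at most one edge, since otherwise their union is a flap.

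For each maximal flap $Y$, let $Y^\circ$ be $Y$ minus the ends of these edges. The nonempty sets $Y^\circ$ are pairwise nonadjacent flaps. Delete each $Y^\circ$ with at least two vertices and put a triangle on its neighbors. The result is $Q$. It is 3-connected, being a torso of $H$.

If $|Y^\circ|\ge2$, the edges incident with $Y^\circ$ contain a cycle, since otherwise they form a forest with at least four leaves. Three disjoint paths from this cycle to $N(Y^\circ)$ realize the triangle. This proves (1).

For (2), only the last assertion needs comment. A gate $g$ without a neighbor in $\beta(N(U))$ would lie outside $\beta(N(U)-g)$, contrary to $g\in V(H)$.

By (2), every $\beta(T)$ in question meets $V(Q)$, so $\beta_Q$ is a haven. Let $|T|\le3$. If $H-T-\beta_H(T)$ is empty, then $Q/\beta_Q(T)$ has at most four vertices. Otherwise this set lies in a maximal flap $Y$, and $Q/\beta_Q(T)$ is a contraction of $Q/\beta_Q(N_H(Y))$. The latter graph is a minor of a triangular prism with an extra vertex joined to each of its two triangles. Hence it is planar. ∎

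By (3), any union of components of $Q-T$ other than $\beta_Q(T)$, where $|T|\le3$, can be drawn in a disc with $T$ on the boundary.

The *projection* of a vertex of $G$ is the vertex itself if it lies in $Q$, and otherwise the gate set of its component. Spread sets project to spread sets: merge blocks until every branch set meets $Q$, then take traces.

Conversely, anchored grids of $Q$ lift to anchored grids of $G$. Indeed, let $T'$ consist of the vertices of $Q$ whose branch sets meet $T$. The lift of $\beta_Q(T')$ is connected, avoids $T$, and meets $\beta(T\cup T')$. So it lies in $\beta(T)$.

## 4. Polar graphs and zones

A graph $J$ is *$c$-polar* with *pole* $S\subseteq V(J)$ if:

- **(P1)** $J/S$ has genus at most $c$.
- **(P2)** $S$ roots no $c$-grid.
- **(P3)** There is no $K_{2,c}$ model whose two branch sets on one side avoid $S$ and whose other $c$ branch sets all meet $S$.

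Here $c\ge3$ and $J/\emptyset=J$. The class is minor-closed: take as the new pole the vertices whose branch sets meet $S$. We may assume $S\ne\emptyset$. We keep parallel edges in $J/S$, fix a drawing of it in a surface $\Sigma$, and write $o$ for the image of $S$.

A *zone* in a connected graph $J$ is a grid with union $K$ such that $J-K$ is connected and adjacent to every border branch set, and $J/(J-K)$ is planar. A zone has *no jumps*: adjacent branch sets lie in a common $2\times2$ block, and only border sets have neighbors outside $K$.

**Lemma 4.1.** Let $J$ satisfy (P1) and (P2), and let the branch sets of a grid partition $V(J)$. Every large subgrid contains a large subgrid that is a zone avoiding $S$ and is drawn, with its incident faces, in an open disc of $\Sigma-o$.

*Proof.* By (G2), take a large subgrid that avoids $S$ and the border. Contract each of its branch sets, and contract its connected complement. A large wall in a surface of bounded genus has a large subwall drawn in a disc in the standard way [4, Lemma 7]. The rest of the contracted graph is connected and attaches all around this subwall, so it lies outside the disc. The inner part of the subwall is the required subgrid. ∎

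Any grid extends to a partition of its component. So every large grid has a large coarsening that is such a zone, and (G2) lets us avoid further sets. In particular, none of the following roots a large grid:

- the closed neighborhood of a vertex;
- the closed neighborhood of a facial cycle avoiding $o$;
- $S$ together with the vertices on faces at $o$.

**Lemma 4.2.** For every $h$ there are $\alpha\ge3$ and $c$ as follows. Let $G$ be $K_h$-minor-free, with a haven $\beta$ of large order. There are $A_0$ with $|A_0|\le\alpha$, and $S\subseteq B\subseteq V(G)-A_0$, such that:

1. Each component $U$ of $G-A_0-B$ differs from $\beta(N_G(U))$. The set $\Omega_U=N(U)\cap B$ has size at most $\alpha$. Either $\Omega_U\subseteq S$ or $|\Omega_U|\le3$.
2. Let $M$ be the torso of $G-A_0$ on $B$, with one new vertex joined to each distinct $\Omega_U\not\subseteq S$. Then $M$ is $c$-polar with pole $S$.

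*Proof.* A haven of order $3\theta$ induces a tangle of order $\theta$. The structure theorem ([20, (3.1)], in the form of [4, Theorem 1]) gives a bounded set $A_0$. It writes $G-A_0$ as a graph drawn in a surface of bounded genus, with pieces attached along empty discs.

Boundedly many pieces are disjoint *vortices*. A vortex has a path decomposition of bounded adhesion whose $i$th bag contains the $i$th vertex on its disc. Every other piece has at most three attachments. No piece contains a large side of the tangle.

Let $S$ consist of the vortex attachments and adhesion sets. Let $B$ consist of $S$ and the drawn vertices. Then (1) holds, and $M$ is a drawn graph with boundedly many vortices of bounded width. Property (P1) follows.

Minors of such graphs have treewidth bounded in terms of their radius [8]. Adding a vertex adjacent to a whole vortex increases its width by one. So no vortex roots a large grid, and (G2) gives (P2).

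For (P3), consider a model $U,U',B_1,B_2,\dots$ with many sets $B_i$. In each $B_i$, take a path from a neighbor of $U$ to its first vertex $t_i$ in $S$. Keep many paths that end on the same vortex. Contracting $U$ and the vortex disc makes them parallel edges.

By Euler's formula, all but boundedly many of their corners lie in discs bounded by two of these edges and containing neither $U'$ nor another vortex. So there is a long run of consecutive such discs, with attachments $t_0,\dots,t_{q+1}$ in vortex order. Together, $U$, the two outer paths and the bags at $t_0$ and $t_{q+1}$ separate $t_1,\dots,t_q$ from $U'$. Each of $B_1,\dots,B_q$ must therefore meet one of those two bags. This bounds $q$. ∎

We can now find zones through $M$. Start with a large anchored grid of $G$. Pass to a subgrid avoiding $A_0$, merge blocks so that each branch set meets $B$, and extend to a partition of a component of $G-A_0$. Use (G2) to avoid any prescribed sets that are not spread. Take traces, assign each new vertex of $M$ to an adjacent trace, and apply Lemma 4.1. This gives:

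**(Z)** The grid has a large coarsening that avoids the prescribed sets and traces to a zone of $M$. In particular, it has no jumps in $G-A_0$.

**Lemma 4.3.** There is $b_0=b_0(h)$ as follows. Let $Q$ be a $K_h$-minor-free core in which no vertex neighborhood is spread. Every large anchored grid has a large coarsening that is a zone of $Q$ and avoids a prescribed bounded set. For every peripheral cycle $F$ in this zone, $N[F]$ roots no $b_0$-grid.

*Proof.* Apply Lemma 4.2 and (Z) to $Q$, also avoiding $N(A_0)$. Discard the two outer rings and call the remainder $K$.

A component $U$ of $Q-A_0-B$ that meets or is adjacent to $K$ lies in the original branch sets. So it has no neighbor in $A_0$. By Lemma 3.1, all components with this attachment set can be drawn in place of the corresponding new vertex of $M$. The torso $Q'$ of $Q-A_0$ on $B$ and these components therefore satisfies (P1). It satisfies (P2) by tracing to $M$.

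All edges of $Q'$ at $K$ are edges of $Q$ and are drawn in a disc. So $K$ is a zone of $Q$. A peripheral cycle $F\subseteq K$ has nothing inside it and thus bounds a face. A large grid of $Q$ rooted at $N[F]$ has a large subgrid avoiding $A_0$. Its trace on $Q'$ contradicts the remark after Lemma 4.1. ∎

## 5. Exact computation in polar graphs

A connected set $F$ is *$b$-crossing* if it contains $b^2$ disjoint connected subsets joined in the pattern of the $b\times b$ grid by disjoint paths whose interiors avoid the subsets. Such a set roots a $b$-grid. We take $b\ge2$.

**Lemma 5.1.** For all $b,c$ there is $b'$ such that, in a $c$-polar graph, a connected set $F$ is $b$-crossing whenever $N[F]$ roots a $b'$-grid.

*Proof.* Take a zone rooted at $N[F]$ and divide it into $b^2$ blocks of order 21. The set $F$ comes within one ring of the center of each block and leaves the block. So it contains a path that meets rings 2 to 5 of the block and stays off its border.

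Contract the middle branch set on each side of the block. Any three vertices miss one of these four rings, and one of the four half-rows or half-columns leading to the contracted sets. Menger's theorem gives four disjoint paths from our path to those sets. Join the paths across adjacent blocks. ∎

**Theorem 5.2.** Fix $b$ and $c$. The following are decidable in logspace:

1. whether a graph is $c$-polar;
2. whether two vertices of a $c$-polar graph lie in a connected set that is not $b$-crossing.

The algorithm is given neither the pole nor the drawing. In this section graphs are connected and embeddings are cellular. For $R\subseteq\Sigma$, put $\operatorname{Ball}_0(R)=R$. Let $\operatorname{Ball}_{i+1}(R)$ be the union of the closed faces meeting $\operatorname{Ball}_i(R)$. Write $J_Y$ for $J$ with each component of $J-Y$ contracted.

### 5.1 Locating the pole

**Lemma 5.3.** For every $w$ there is $\rho$ as follows. Let $v$ lie in the central branch set of a large zone drawn in a disc. There are a vertex $u$ within $\rho$ rings of the center and a cycle $C\subseteq Y=\operatorname{Ball}_\rho(u)$ surrounding $v$, with this property. For every path $\Pi$ from $v$ leaving the zone, $\Pi\cap Y$ roots a $w$-grid in the closed disc of $C$. It still roots a $w$-grid after the components outside $Y$ are contracted.

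*Proof.* Fix a large $q$. A *noose* is a simple closed curve meeting the graph only in vertices. Consider nooses in the zone that pass through between one and $q-1$ vertices and whose closed disc contains $v$. Choose one whose disc has the most vertices, and let $u$ lie on it. The noose stays within $O(q)$ rings of the center, since otherwise it crosses at least $q$ rows.

Let $C_1,\dots,C_q$ be the successive innermost disjoint cycles around this disc. Each lies in the faces meeting its predecessor, so all lie in a bounded ball $Y$ about $u$. There are $q$ disjoint $C_1$–$C_q$ paths. Otherwise, planar Menger gives a noose with a larger disc. Choose these paths with the fewest edges outside the cycles.

We claim each path meets each cycle in a subpath. Call a subpath with both ends on $C_i$ an *arch* if the rest lies outside $C_i$, and a *dip* if it lies inside. A dip on $C_i$ meets $C_{i-1}$, by the choice of $C_i$, and so gives an arch on $C_{i-1}$.

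Take an arch with $i$ least. There is then no dip on $C_i$, so no other path meets the arc under the arch. Rerouting along this arc contradicts minimality. This proves the claim.

The cycles and paths form a cylindrical grid, and $\Pi$ meets every cycle. Cut the cylinder at one of two opposite columns, so that at least half of these meetings are far from the cut. Apply (G1) and take $C=C_q$.

Finally, a component strictly between $C_i$ and $C_{i+1}$ has at most one neighbor on $C_{i+1}$, since that cycle is innermost. So at most one path uses the component, and the grid survives contraction. ∎

The next lemma cuts such a disc out of the graph without knowing the pole.

**Lemma 5.4.** Fix $c$ and $\rho$. Given a $c$-polar graph $J$, one can list vertex sets in logspace with the following property. Whenever $v,u,C$ are as in Lemma 5.3 for a sufficiently large zone in $\Sigma-o$, some listed set $K$ contains the closed disc of $C$. Moreover, $J-K$ is connected and $J/(J-K)$ has genus at most $c$.

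*Proof.* Fix $m$ large in terms of $c$ and $\rho$. Let $C^*$ run once around ring $2\rho+2m$. Take a computed spanning tree of $J$, rooted outside the zone. For $y\in C^*$, let $U_y$ be the shortest initial segment of the tree path from $y$ that meets $m$ rings. It avoids $S$ and $\operatorname{Ball}_\rho(u)$. Fix $y_0\in C^*$.

Suppose $U_y$ and $U_{y_0}$ are disjoint. Fewer than $m$ vertices miss a ring meeting $U_y$, a ring meeting $U_{y_0}$, and a row joining them. So Lemma 2.1 produces $m$ disjoint paths between the two sets. By (P3), fewer than $c$ of these paths meet $S$.

The remaining paths are drawn in $\Sigma$. They become parallel edges when $U_y$ and $U_{y_0}$ are contracted. A face of this two-vertex graph is incident with at most $2c+2$ edges, because $K_{3,2c+3}$ has genus greater than $c$. The ball avoids the two contracted sets, and each increase of its radius crosses at most one further layer of edges. So the number of paths meeting the ball is bounded in terms of $c$ and $\rho$.

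Hence one of the computed paths avoids both $S$ and the ball. Together with $U_y$ and $U_{y_0}$, it gives a walk $R_y$ from $y$ to $y_0$ that avoids $S$ and the disc of $C$. If the two segments intersect, they already contain such a walk.

For each edge $e=yy'$ of $C^*$, form the closed walk $\gamma_e=R_y+e+R_{y'}$. These walks sum to $C^*$. Since $H_1(\Sigma-\{o,v\})$ has dimension at most $c+1$, a sum of at most $c+1$ of them is homologous to $C^*$. Let $Y^*$ be their union. It is connected. Every $v$–$o$ arc has odd intersection number with $C^*$, so it meets $Y^*$.

Let $K$ be the component of $J-Y^*$ containing $v$. It contains the disc of $C$ and avoids $S$. Its complement is connected, and $J/(J-K)$ is a minor of $J-S$.

The set $K$ is specified by boundedly many vertices and indices of computed paths. List all sets specified in this way. ∎

**Lemma 5.5.** Fix $c$ and $b'$. Given a $c$-polar graph $J$ and a bounded set $Z$, one can list sets $S_0\supseteq Z$ in logspace so that one of them has these properties:

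1. It contains every connected set that meets $Z$ and roots no $b'$-grid.
2. $J/S_0$ has bounded genus.
3. $S_0$ roots no large grid.

*Proof.* Let $S^+$ be $S$ together with the vertices on faces at $o$. Increasing $b'$, we may assume $S^+$ roots no $b'$-grid.

We claim $J[S^+]$ has at most $c+1$ components. Call them $Z_1,\dots,Z_p$. Let $\chi_i$ be the set of edges from $S\cap Z_i$ to $J-S$. Each segment of a facial walk between consecutive visits to $o$ starts and ends in the same $\chi_i$. So each $\chi_i$ is a cocycle.

If $p>c+1$, there is a nonempty $I\subseteq\{1,\dots,p-1\}$ such that $\sum_{i\in I}\chi_i$ is the edge boundary in $J/S$ of a set $W$ avoiding $o$. Then no edge of $J$ leaves $W\cup\bigcup_{i\in I}(S\cap Z_i)$. This contradicts connectivity.

By trying all choices, we may therefore enlarge $Z$ to meet every $Z_i$.

For each set $K$ from Lemma 5.4 satisfying its last two conditions, embed $J/(J-K)$ by (EK). List all balls $Y$ of a suitable bounded radius that avoid the contracted vertex and for which $J_Y$ has suitably bounded treewidth.

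Call $v$ *screened* if, for some listed $Y$, every path of $J_Y$ from the image of $v$ to the image of $Z$ meets $Y$ in a set rooting a $b'$-grid of $J_Y$. This is decidable by (EJT). Let $S_0$ be the set reachable from $Z$ through unscreened vertices.

A connected set containing a screened vertex and meeting $Z$ roots a $b'$-grid of $J$. This gives (1), and hence $S\subseteq S_0$. Since $J[S_0]$ has at most $|Z|$ components, (2) follows from (P1).

Suppose (3) fails. Take a large zone rooted at $S_0$ and avoiding $Z$. Choose a path $\Pi\subseteq S_0$ from its central branch set to $Z$. By Lemmas 5.3 and 5.4, some listed $K$ contains a large grid rooted at $\Pi$.

Now work in the *computed* embedding of $J/(J-K)$. By Lemma 4.1, this grid has a large coarsening that is a zone avoiding $Z$ and the contracted vertex. Its central branch set contains a vertex $v'\in\Pi$. Lemma 5.3, with $w=b'$, gives a ball $Y$ that screens $v'$.

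The graph $J_Y$ is planar, and all its vertices are within boundedly many faces of one vertex. So it has bounded treewidth, and $Y$ is listed. This contradicts $v'\in S_0$.

The constants are chosen first for this last application of Lemma 5.3, and then for the earlier one. ∎

### 5.2 Reducing a surface to bounded treewidth

A vertex is *$d$-insulated* if it is surrounded by $d$ disjoint cycles bounding nested discs in $\Sigma-o$.

**Lemma 5.6.** Fix $g$ and $d$. Given an embedded graph $H$ of genus at most $g$ with a vertex $o$, one can list subgraphs in logspace, one of which has bounded treewidth. Each is obtained by repeatedly deleting a $d$-insulated vertex or a component not containing $o$.

*Proof.* A connected set $R\subseteq\Sigma$ is *$i$-enclosed* if $\operatorname{Ball}_i(R)$ lies in an open disc of $\Sigma-o$. For a subgraph $R$ this is decidable in logspace. The ball must avoid $o$, and the component of its complement containing $o$ must have Euler characteristic $\chi(\Sigma)-1$.

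A $d$-enclosed subgraph is insulated by $d$ cycles within its ball. Call a point *$i$-exposed* if it is not $i$-enclosed. Deletions preserve exposure. Points within $j$ faces of an $i$-exposed point are $(i+j)$-exposed. A *link* is a curve made of at most $d$ arcs, each in a closed face.

**Sweeping a walk $v_0\dots v_\ell$.** Start at position $a=0$. If $v_a$ is not $d$-enclosed, advance one position. Otherwise mark the longest $d$-enclosed subwalk $P=v_a\dots v_b$ as a *piece*. Find the last position $a'$ with $v_{a'}\in\operatorname{Ball}_d(P)$, and continue at $a'+1$.

Delete the pieces from last to first, and keep the component of $o$. Later pieces avoid the insulating cycles of earlier ones, so the deletions are legal. A cycle through a piece can be pushed onto its first insulating cycle. Thus the remaining graph carries all of $H_1(\Sigma)$ and is again cellular. A sweep takes logarithmic space.

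The sweep also defines a curve with the same ends as the walk. In each piece, follow the walk to a vertex linked to $v_{a'}$, and take that link.

After the deletions, a piece with $b<\ell$ lies in one closed face together with its next edge. By maximality, its points are $(d+1)$-exposed. It follows that the whole curve is $O(d)$-exposed, unless the entire walk was one piece.

**Exposing the homology.** Suppose the closed curves exposed so far span a proper subspace $\mathcal H$ of $H_1(\Sigma)$. Some fundamental cycle of the current graph has class outside $\mathcal H$. Choose a shortest subwalk of it that can be closed by a link to a curve with class outside $\mathcal H$. Sweep this subwalk without its last vertex. Close the resulting curve with the last edge and the link.

By minimality, each shortcut changes the class by an element of $\mathcal H$. So the new class is outside $\mathcal H$. The curve is $O(d)$-exposed. This also holds if the swept walk was empty or a single piece: the curve then has diameter $O(d)$ in faces and lies in no disc.

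After at most $g$ sweeps, the exposed curves span $H_1(\Sigma)$. Connect each to $o$ by sweeping a tree path from $o$ to a face meeting it. We obtain a connected set $T\ni o$ that carries all the homology and is $\rho$-exposed for a constant $\rho$. The algorithm tries all sequences of at most $2g$ such sweeps.

**The last deletion.** Delete all $(\rho+d+2)$-enclosed vertices. None lies in $\operatorname{Ball}_{d+2}(T)$. For $1\le i\le d+2$, the subcomplex $\operatorname{Ball}_i(T)$ is connected and carries all the homology. So its complementary components are open discs. Their successive boundaries give $d$ insulating cycles around each deleted vertex, and all these cycles are retained.

The algorithm does not know $T$. It checks that every component of the set to be deleted is $d$-enclosed, which holds for the correct choices by the same argument. More precisely, it checks this for each component of the union of the closed faces incident with deleted vertices, and verifies that every component of the $d$-ball of that union lies in an open disc of $\Sigma-o$. The successive outer boundaries then provide retained insulating cycles. For the correct choices this ball avoids $\operatorname{Ball}_1(T)$, so the check succeeds. Other choices are discarded if it fails.

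If the result contained a large grid, Lemma 4.1 would place a surviving vertex at the center of a large zone of the graph before the last deletion. That vertex would have been deleted. So the treewidth is bounded. ∎

### 5.3 Proof of Theorem 5.2

Fix $p$ and take $d$ from (RS). For each $S_0$ from Lemma 5.5 with $J/S_0$ of bounded genus, apply Lemma 5.6 to $J/S_0$. Perform the same deletions in $J$, obtaining $J'$.

By (RS), this preserves all systems of $p$ disjoint paths with prescribed ends in $S_0$. The same holds after deleting any other vertices of $S_0$. For the correct choices, $J'$ has bounded treewidth, since any large grid has a large subgrid avoiding $S_0$. Discard choices that exceed this bound.

For (2), let $Z$ be the two given vertices, put $p=2b^2$, and take $b'$ from Lemma 5.1. A connected set $F\subseteq S_0$ is $b$-crossing in $J$ exactly when it is so in $J'$. For the correct choice, every connected set containing $Z$ that is not $b$-crossing lies in $S_0$. Use (EJT) to test whether some listed pair $(S_0,J')$ has such a set.

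Taking $Z$ to be the terminals also solves the $p$-disjoint-paths problem on polar graphs. By trying all branch vertices and their incident edges, we can test for a fixed topological minor, and hence a fixed minor. This remains possible after adding one edge, by guessing how that edge is used.

The $c$-polar graphs have finitely many excluded minors [21]. For (1), insert the edges in input order and test for these minors after each insertion. Reject at the first success. Every test is made on a polar graph plus one edge. ∎

## 6. A decomposition separating the havens

Let $\mathcal T_k$ consist of the havens defined by $2k$-linked sets of size $4k$, restricted to order $k$. It can be listed in logspace. Fix a *root* haven $\beta_0$ of order $k$ that extends to order $2k$, and include it in $\mathcal T_k$.

A set $X$ with $|N(X)|<k$ *contains* $\beta$ if $\beta(N(X))\subseteq X$. Put $f(X)=(|N(X)|,|X|)$, ordered lexicographically. A *cut* for two distinct havens is an $f$-minimum set that contains exactly one of them and does not contain $\beta_0$.

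Cuts exist, and each has the form $\beta(T)$. So they are connected and can be listed in logspace. By definition:

**(M)** Every cut $X$ contains a haven such that each proper subset of $X$ containing this haven has more neighbors than $X$.

**Lemma 6.1.** Any two cuts are nested, or are disjoint and nonadjacent.

*Proof.* We uncross as Gomory and Hu do [12]. For cuts $X,X'$, consider the corners
$$I=X\cap X',\quad O=V-N[X]-N[X'],\quad L=X-N[X'],\quad L'=X'-N[X].$$
An extension of each haven selects one corner, and $\beta_0$ selects $O$. The sets $I$, $X\cup X'$, $L$ and $L'$ separate their respective corners from the other three. They satisfy
$$f(I)+f(X\cup X')\le f(X)+f(X'),\qquad f(L)+f(L')\le f(X)+f(X').$$

There are two cases. In the first, two opposite corners hold a haven from the first defining pair and a haven from the second, respectively. Minimality forces equality in the corresponding inequality, with its two terms equal to $f(X)$ and $f(X')$. Comparing sizes gives nesting for the first inequality, and disjointness and nonadjacency for the second.

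Otherwise one pair occupies $I,O$ and the other occupies $L,L'$. The inequalities force all six values to be equal. In particular $|I|=|X|$, so the cuts are nested. ∎

The cuts and $V(G)$ form a rooted tree under inclusion, invariant given $\beta_0$. The *own vertices* of a node $X$ are its vertices lying in no child. Let $G_X$ be $G[X]$ with each child contracted. A haven *lives* at the smallest node containing it. Distinct havens live at distinct nodes.

**(D)** Every grid of order at least $4k$ in $G_X$ lifts to a grid that is $(k-1)$-anchored for a haven living at $X$.

Indeed, one vertex from each row of a lifted $4k$-subgrid gives a $2k$-linked set. Its haven is contained in $X$. It is contained in no child, since no row lies inside a child.

## 7. Invariant faces

Fix a $K_h$-minor-free graph $G$ and a haven $\beta$ of order $k$. All constants in Sections 7 and 8 depend only on $h$. We choose $k$ last, large enough for all of them.

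Let $s=2\alpha+1$. Apply Section 6 at order $s$, with the restriction of $\beta$ as root. Call the children of the root *bulbs*, and let $G_1$ be $G$ with the bulbs contracted. By (D), large grids of $G_1$ lift to $2\alpha$-anchored grids.

For $T\subseteq V(G_1)$, form $\partial T$ by replacing each contracted vertex with the neighborhood of its bulb. The components containing the images of $\beta(\partial T)$ form a haven of $G_1$.

For $A\subseteq V(G_1)$ with $|A|\le\alpha$, let $J_A$ be the core of $G_1-A$. Let $\pi_A$ denote contraction followed by projection to $J_A$. Vertices mapped into $A$ have empty projection.

**Lemma 7.1.**

1. There is a constant $c_1$ such that $J_A$ is $c_1$-polar when $A$ is the image of the set $A_0$ from Lemma 4.2.
2. If $X$ is spread in $G$, then $\pi_A(X)$ roots a large grid of $J_A$, for every $A$.

*Proof.* (1) The graph $J_A$ is a minor of $G-A_0$. Let $S^*$ consist of $S$ and the components $U$ with $\Omega_U\subseteq S$. Take as pole the vertices whose branch sets meet $S^*$.

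A large grid rooted at this pole lifts to a $2\alpha$-anchored grid. After merging blocks, all its branch sets meet $B$, and hence $S$. Tracing to $M$ proves (P2).

Likewise, lift a large model violating (P3). Its two special sets meet $B$, since otherwise only three of the other sets could reach them. All the other sets meet $S$. So the model traces to one violating (P3) in $M$.

For (P1), consider each attachment set $\Omega\not\subseteq S$. Let $I_\Omega$ consist of the vertices of $J_A$ whose branch sets lie inside components attached at $\Omega$. It has at most three neighbors. It is on the small side of the haven, because $\beta(A_0\cup\Omega)$ avoids those components. So it can be drawn in a disc by Lemma 3.1. Contract the traces of the other branch sets in $M/S$, and put this drawing in place of the new vertex for $\Omega$.

(2) By (Z), take an anchored grid rooted at $X$ that has no jumps in $G-A_0$. Make it avoid the neighborhoods of the bulbs meeting $A_0$, and thus those bulbs.

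Any other bulb meets fewer than $s$ rows and columns, since those missing its neighborhood lie in the haven component. Away from the border, it therefore meets only branch sets within distance $s$ of one another.

Take squares of radius $s$ whose centers are spaced $10s$ apart, joined along their central rows and columns. After the bulbs are contracted, the squares remain disjoint, and the connections remain disjoint outside the squares. This gives a large grid in $G_1$ rooted at the image of $X$. At most $(s|T|)^2$ of its branch sets miss the haven component for $T$. So a large subgrid is anchored. Delete $A$ and project to the core. ∎

Call $A$ *valid* if $J_A$ is $c_1$-polar. By Theorem 5.2, this is decidable in logspace. Let $A^*$ be the set of uncontracted vertices belonging to every valid set. It is invariant and contained in $A_0$. **From now on, $Q$ is the core of $G-A^*$.**

**Lemma 7.2.** No vertex neighborhood is spread in $Q$.

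*Proof.* First, $N_G(v)$ is not spread for $v\notin A^*$. This is clear if $v$ lies in a bulb. Otherwise some valid $A$ omits $v$, and $\pi_A(N(v))$ lies in the closed neighborhood of one vertex. Apply Lemma 7.1(2) and the remark after Lemma 4.1.

Now suppose $N_Q(v)$ roots a large anchored grid, which we may assume avoids $v$. Choose one root in each branch set. A root not adjacent to $v$ in $G$ is a gate of a component adjacent to $v$. Such a component has at most two other gates.

Lift the grid, giving each such component entirely to one of those gates, and to a chosen root when possible. At least half the branch sets now meet $N_G(v)$. This contradicts the first paragraph by (G1). ∎

Choose $b$ large in terms of $b_0$ and $\alpha$. For $x\in V(Q)$, define $K(x)\subseteq V(Q)$ as follows. It contains $y$ if, for some valid $A$, a connected set of $J_A$ that is not $b$-crossing meets both $\pi_A(x)$ and $\pi_A(y)$. These sets are invariant and computable by Theorem 5.2.

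Consider a large anchored zone from Lemma 4.3. Make it avoid the projections of $A_0$ and of the neighborhoods of the bulbs meeting $A_0$. After its complement is contracted, it is a plane graph in which every separator of size at most two contains the contracted vertex. So, away from the border, its face boundaries are exactly the peripheral cycles in the zone. Two vertices there share at most two faces.

**Lemma 7.3.** If $x$ is within two rings of the center, then $K(x)$ lies in the zone and contains all faces at $x$.

*Proof.* Let $F$ be a face at $x$. Add the components of $G-A^*-V(Q)$ realizing its torso edges, obtaining a connected set $\widehat F$. By the choice of the zone, $\widehat F$ avoids $A_0$ and the bulbs meeting it. Let $A$ be the image of $A_0$.

The image of $\widehat F$ lies in the haven component of $G_1-A$. Let $F'$ be its trace on $J_A$, or a single gate if that trace is empty. Then $F'$ is connected and meets $\pi_A(y)$ for every $y\in F$.

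A $b$-grid rooted at $F'$ would lift to a $2\alpha$-anchored grid rooted at $\widehat F$. Merging blocks and tracing to $Q$ would give a $b_0$-grid rooted at $N_Q[F]$. This contradicts Lemma 4.3. So $F\subseteq K(x)$.

Conversely, let $F'\subseteq V(J_A)$ witness $y\in K(x)$ for a vertex $y$ outside the zone. Add the components of $G_1-A-V(J_A)$ adjacent to $F'$, and take the preimage in $G$. This is a connected set in $G-A^*$ containing $x$ and $y$.

Its trace crosses the rings of the zone, so it is spread by (G1). Its projection lies in $N[F']$. Lemmas 7.1(2) and 5.1 now show that $F'$ is $b$-crossing, a contradiction. ∎

Let $\mathcal F_0$ consist of the peripheral cycles $F$ of $Q$ such that, for every $x\in F$, we have $F\subseteq K(x)$ and $Q_{K(x)}$ is planar. Such a cycle bounds a face in every plane embedding of $Q_{K(x)}$. So (EK) lists $\mathcal F_0$ in logspace.

Let $\mathcal F$ consist of the $F\in\mathcal F_0$ for which any two vertices of $F$ lie together on at most two members of $\mathcal F_0$. A *chart* is a connected component of $\mathcal F$ under the relation of sharing an edge. A vertex is *regular* if all its incident edges lie on members of $\mathcal F$, and all members through it belong to one chart.

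**Lemma 7.4.** The set of irregular vertices is not spread.

*Proof.* Otherwise it roots a zone as above. For $x$ near the center, Lemma 7.3 shows that $Q_{K(x)}$ is a contraction of the planar quotient of the zone.

Hence every face at a central vertex $v$ belongs to $\mathcal F_0$. Every member of $\mathcal F_0$ meeting such a face lies in the zone and is itself a face. So the members of $\mathcal F$ through $v$ are exactly its faces, and $v$ is regular. ∎

## 8. The main chart and its orderings

**Lemma 8.1.** One component of the subgraph induced by the regular vertices contains a large subgrid of every large anchored grid of $Q$. It can be found invariantly in logspace.

*Proof.* By (G2) and Lemma 7.4, every large anchored grid has a large regular subgrid. Suppose two such subgrids $\Gamma_1,\Gamma_2$ lie in different components. Fix a large $q=\ell^2$.

Since both grids are anchored, Menger's theorem gives $2q$ disjoint paths between them, with ends in distinct rows of each. Choose the paths of minimum total length. They then meet no other rows. In each $\Gamma_i$, choose a $q$-subgrid $\Gamma_i'$ in untouched rows, with at least $q$ rows above it and $q$ columns beside it.

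Contract each top branch set of $\Gamma_i'$, and delete the rest of $\Gamma_i'$. Fewer than $q$ vertices cannot separate the two top rows. They miss one of the $2q$ paths together with both its end rows. In each grid they also miss a top vertex with the column above it, a row above $\Gamma_i'$, and a column beside it.

So there are $q$ disjoint paths between the top rows. By the Erdős–Szekeres theorem, $\ell$ of them occur in the same or opposite order. They join the subgrids into an $\ell$-grid. Each path contains an irregular vertex, so we may take every branch set of the middle row to contain one.

The new grid is anchored, since at most $2|T|^2$ of its branch sets miss $\beta_Q(T)$. Now (G1) contradicts Lemma 7.4.

To recognize the component $C$, fix a large $\rho$. Search for a set of size $2\rho$ that is $\rho$-linked in $Q[C]$, with each majority component contained in the corresponding $\beta_Q(T)$. A large anchored grid supplies such a set. Conversely, such a set supplies a large anchored grid. ∎

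This component and its neighborhood lie in a single chart, the *main chart*. Let $D=D_\beta$ be its vertex set. Then $Q[D]$ has large anchored grids. Moreover, $V(Q)-D$ and its closed neighborhood are not spread.

Say that $W\subseteq V(G)$ has *rank at least $m$* if $\beta(T)$ meets $W$ whenever $|T|<m$.

**Lemma 8.2.** There are constants $m,e$ as follows. Given $W$ of rank at least $m$, one can compute invariantly in logspace a nonempty family of at most $(2|W|)^e$ linear orders of $D$.

*Proof.* A *flag* is a cycle of the main chart with one of its edges directed. There are three involutions on flags: reverse the edge, switch to the other edge at its tail, and switch to the other cycle through the edge if there is one. They act transitively. By (R), each flag determines an order of the flags, and hence of $D$. We must select few flags.

**Marks.** Let $W'$ be the projection of $W-A^*$ to $Q$. It has size at most $3|W|$ and large rank. Put $p=h^2$. Choose $\rho$ so large that $Q-D$ has no haven of order $\rho$ whose components lie in those of $\beta_Q$.

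Menger's theorem gives many disjoint paths from $W'$ to distinct rows of an anchored grid in $Q[D]$. Let $L$ be the set of their starting points, of large constant size. All but $2|T|$ vertices of $L$ lie in $\beta_Q(T)$. So no subset of $L-D$ with more than $4\rho$ vertices is $\rho$-linked in $Q-D$.

Suppose $|L\cap D|<p$. Any large subset of $L-D$ has two large subsets separated in $Q-D$ by fewer than $\rho$ vertices. Use the unique minimum separator closest to the first subset, and repeat on the second. After $p-1$ steps, we have $p$ subsets of size greater than $p\rho$, pairwise separated by the union $T$ of these separators.

In each subset choose a vertex whose path avoids $T$. Let $C_i$ be its component in $Q-D-T$, and put $X_i=N(C_i)\cap D$. The $C_i$ are distinct, and the paths give distinct representatives $x_i\in X_i$.

If instead $|L\cap D|\ge p$, take $C_i=\emptyset$ and let the $X_i$ be distinct singletons in $W'\cap D$.

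In both cases the *marks* $X_1,\dots,X_p$ are specified by boundedly many vertices of $W'$. Consider all specifications for which the nonempty $C_i$ are distinct and the marks have distinct representatives. For each flag, encode the chart, the marks and the flag in the order determined by that flag. For each specification, retain the flags of least code.

These flags form one orbit of the group $\Gamma$ of permutations of $D$ preserving the chart and each mark. The group acts freely on flags. It remains to bound $|\Gamma|$.

**The group bound.** Take $t$ from (GNW), and suppose $|\Gamma|>4t^2$. Call a vertex *small* if its orbit has size at most $t$.

No cycle of the chart contains two small vertices. Such an ordered pair would have at most $t^2$ images, each determining at most four flags. Since adjacent cycles share an edge, the set $Z$ of vertices that are not small is connected in the chart. Every small vertex has a neighbor in $Z$.

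Let $O_i\subseteq X_i$ be the orbit of $x_i$. If one orbit occurs for $h$ indices, it has at least $h$ vertices. The corresponding $C_i$ are then nonempty and adjacent to all its vertices. This gives a $K_{h,h}$ minor, and so a $K_h$ minor.

Hence $h$ of the orbits are distinct. For each of them, contract $C_i\cup O_i$ if $O_i$ is small, and contract $C_i$ otherwise. Keep the chart edges within $Z$. Join the contracted vertex only to the chart neighbors of $O_i$ in the first case, and only to $O_i$ in the second.

This is a minor of $Q$. The group $\Gamma$ acts on it and fixes $h$ vertices adjacent to $Z$. All its orbits in $Z$ exceed $t$, contrary to (GNW). ∎

## 9. Reduction to bounded treewidth

Fix $k$ large enough for Sections 7 and 8. If $\mathcal T_k$ is empty, then $G$ has bounded treewidth and (ES) applies. Otherwise choose $\beta_0\in\mathcal T_k$ and construct the tree of Section 6. If no haven lives at $X$, then $G_X$ has bounded treewidth by (D).

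**Lemma 9.1.** If $\beta$ lives at $X$, then deleting from $G_X$ its own vertices in $D_\beta$ leaves bounded treewidth.

*Proof.* Use the sets $A^*$, $Q$ and $D$ for $\beta$. Let $U$ be a component of $G-A^*-V(Q)$. We claim that a child $Y$ which avoids $A^*$ and has a neighbor in $U$ cannot contain exactly one gate $g$ of $U$.

Suppose it does, and let $\beta'$ be its haven from (M).

- If $U$ does not contain $\beta'$, then $Y-N[U]$ does. Its neighborhood lies in $(N(Y)-U)\cup\{g\}$, contradicting (M).
- If $U$ contains $\beta'$, then so does $Y\cap U$. Its neighborhood lies in $(N(Y)\cap N[U])\cup\{g\}$. The gate $g$ has a neighbor in $\beta(N(U))$, and $Y$ does not contain $\beta$. So $N(Y)$ has a vertex outside $N[U]$. This again contradicts (M).

Thus, among the children avoiding $A^*$, at most one has a neighbor in $U$ without lying inside $U$.

Let $E$ be the union of the components of $G-A^*-D$ that meet $V(Q)$. Its projection lies in $N_Q[V(Q)-D]$, so $E$ is not spread.

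Suppose the graph in the statement has a large grid. By (D) and (G2), it has a large subgrid whose lift is anchored and avoids $A^*\cup E$. Every own vertex in this subgrid lies in some component $U$ as above.

Call a child *protruding* if it lies in no such component. Children are pairwise nonadjacent, and each $U$ is attached to at most one protruding child. So the connected subgrid contains at most one protruding child. A large subgrid avoiding that child lies within a single $U$. This contradicts anchoring. ∎

### What to duplicate

Let $\beta$ live at $X$. Put $W_0=V(G)$. For $z\ge1$, let $W_z$ be the union of $N(Y)$ over the children $Y$ with $|Y|\ge z$. Choose the largest $z$ for which $W_z$ has rank at least $m$. Let $\Lambda_X$ be the family of orders given by Lemma 8.2 for $W_z$.

Let $C$ be the $f$-minimum set containing $\beta$ and avoiding $W_{z+1}$. It exists with $|N(C)|<m$, is connected, and is unique by submodularity. Call a child *exceptional* if it meets $N(C)$ or has more than $|X|/2$ vertices. Define
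$$R_X=(X\cap C)-\bigcup_{Y\text{ exceptional}}N[Y].$$
At nodes without a haven, put $R_X=\emptyset$. Call the own vertices in $R_X\cap D_\beta$ *labeled*.

These sets have three properties.

**(a)** $N(R_X)$ is bounded. Every child either lies in $R_X$, or is disjoint from and nonadjacent to it. This follows because there are at most $m$ exceptional children, and every other child is connected and avoids $N(C)$.

**(b)** If a child $Y$ lies in $R_X$, then $|\Lambda_X|\le(|X|/|Y|)^{e'}$ for a constant $e'$.

Indeed, a child of size greater than $z$ has no neighbor in $C$. It cannot equal $C$, since it does not contain $\beta$. So $|Y|\le\min(z,|X|/2)$. The bound follows from $|W_z|\le k|X|/z$.

**(c)** $G_X$ minus its labeled vertices has bounded treewidth.

Inside $R_X$, this is Lemma 9.1. Outside $R_X$, all but boundedly many vertices of $G_X$ lift to sets avoiding $C=\beta(N(C))$. So (D) excludes a large grid there. By (a), the two parts have a bounded interface.

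### The unfolded structure

For a vertex $v$, let $\operatorname{Ch}(v)$ be the chain of nodes $X$ with $v\in R_X$. For a node $X$, let $\operatorname{Ch}(X)$ be the chain of proper ancestors $X'$ with $X\subseteq R_{X'}$. By (a), the chains of adjacent vertices are nested.

A *choice* on a chain assigns an order in $\Lambda_X$ to each of its nodes $X$. Define a colored directed structure $\mathcal U$ with four kinds of vertices.

- There is a **marker** for the empty choice, and for every choice on a chain $\operatorname{Ch}(X)\cup\{X\}$ with $R_X\ne\emptyset$.
- For each such $X$ and each choice $\sigma$ on $\operatorname{Ch}(X)$, there is a **selector** pointing to the marker $\sigma$. The markers extending $\sigma$ to $X$ point to this selector.
- For each vertex $v$ and each choice $\sigma$ on $\operatorname{Ch}(v)$, there is a **copy** $(v,\sigma)$ pointing to $\sigma$.
- For each edge $uv$ and each pair of copies whose choices extend one another, there is an **edge vertex** joined to both copies.

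Finally, let $v$ be a labeled vertex of $X$. Color each copy $(v,\sigma)$ by the position of $v$ in $\sigma(X)$. Move its incidences with edge vertices to the marker $\sigma$, and give them the same color. This loses no information.

**Lemma 9.2.** The structure $\mathcal U$ is invariant given $\beta_0$, is computable in logspace, and has bounded treewidth.

*Proof.* Every ingredient is invariant.

By (b), the product of $|\Lambda_X|$ over all but the last node of a chain telescopes to at most $n^{e'}$. The last factor is polynomial. So a choice can be stored as a mixed-radix integer of $O(\log n)$ bits, and any entry can be recovered in logspace.

For the treewidth, consider a node $X$ and a choice $\sigma$ on $\operatorname{Ch}(X)$. Take the tree decomposition from (c). Replace each contracted child by its neighbors that are not labeled at $X$. Add $N(X)\cup N(R_X)$ to all bags.

Use one restriction of this decomposition for the part outside $R_X$. For each $\lambda\in\Lambda_X$, use another for the part inside $R_X$. Keep the bounded interface in all of them, and glue them along it.

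Replace vertices by the appropriate copies, using the marker for a copy whose incidences were moved. Add the marker $\sigma$ and the selector, if present, to all bags. In the decomposition for $\lambda$, also add the marker extending $\sigma$ by $\lambda$.

The bags are bounded, and the interface of each child copy lies in one bag. Attach the decompositions of the children there recursively. The labeled copies are pendant vertices and need only extra leaf bags. ∎

### Proof of Theorem 1

Encode the colors and directions of $\mathcal U$ by standard invariant gadgets that preserve bounded treewidth. Apply (ES).

At every selector, choose the marker pointing to it with the least canonical number. Select a copy if every nonempty marker on its pointer chain was chosen. Exactly one copy of each vertex of $G$ is selected, and the choices of these copies agree on common nodes. The edge vertices, with the moved incidences restored, give exactly the edges of $G$ between them.

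Order $V(G)$ by the canonical numbers of the selected copies. Selection and decoding use only the canonical form of $\mathcal U$. So the resulting ordered graph depends only on the isomorphism type of $(G,\beta_0)$.

Try all $\beta_0\in\mathcal T_k$, and output a labeling with the lexicographically least adjacency matrix. This is a canonical labeling of $G$. The algorithm is a composition of boundedly many logspace computations. ∎
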